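\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Local determination of metrics from nodal sets]{Local determination of every Riemannian metric from approximate nodal sets of Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For Schr\"odinger operators on compact manifolds of dimension $d\ge2$, we prove that the nodal sets inside an arbitrary open set determine the metric there up to a constant factor. This holds for every smooth metric, and the eigenvalues, the potential and the rest of the manifold are unknown. The $n$th nodal set is needed only up to an error $o(n^{-1/d}/\log n)$, which is sharp up to the logarithm. Consequently, a closed simply connected analytic manifold is determined, up to scaling, by the nodal sets in any small ball. Between negatively curved surfaces, any infinite sequence of nodal sets suffices. For unordered nodal sets on a closed manifold, the only obstruction to uniqueness is a quadratic first integral of the geodesic flow.
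\end{abstract}

\maketitle

\section{Introduction}

It has been known since Sturm's memoirs of 1836 that the zeros of eigenfunctions reflect the coefficients of a differential equation. The inverse nodal problem asks whether they determine these coefficients. We study it for the Schr\"odinger equation
\begin{equation}\label{sch}
-\Delta_g u+qu=\la u\quad\text{on }M,
\end{equation}
where $M$ is a closed connected manifold of dimension $d\ge2$, or a connected open subset with Lipschitz boundary of such a manifold. The metric $g$ and the real potential $q$ are smooth on the closed manifold. If $M$ has a boundary, we impose the Dirichlet or the Neumann condition. The eigenvalues $\la_1\le\la_2\le\cdots$ obey Weyl's law
\begin{equation}\label{weyl}
\la_n\sim c_d\,(n/\vol M)^{2/d}.
\end{equation}
We fix any real orthonormal basis of corresponding eigenfunctions $u_n$. Their zero sets $Z(u_n)$ are the \emph{nodal sets} of \eqref{sch}. They do not change when $(g,q)$ is replaced by $(cg,q/c)$ with a constant $c>0$.

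Our goal is to recover $g$, up to this constant, from local and inexact knowledge of the nodal sets. For the Sturm--Liouville equation $-y''+qy=\la\rho y$, inverse nodal theory began with McLaughlin \cite{Mc}, Shen \cite{Sh} and Hald and McLaughlin \cite{HM1}. Recently Chu, Guo, Meng and Zhang \cite{CGMZ} found, for $\rho=1$, the sharp bounds for every node as $q$ ranges over an $L^1$ ball. Their formulas show that the potential moves the nodes of the $n$th eigenfunction by $O(n^{-2})$, far less than their spacing. By the Liouville transformation, the nodes in any subinterval, known up to $o(1/n)$, therefore determine a smooth $\rho>0$ there up to a factor, whatever the potential is. This is the statement that we carry over to higher dimensions.

Much less is known when $d\ge2$. Hald and McLaughlin \cite{HM2} recovered the potential from nodal lines on rectangles with a Diophantine aspect ratio, and Lee and McLaughlin \cite{LM} studied the density of a rectangular membrane. Klawonn \cite{Kl} identified members of several separable families from their nodal counts. Cheng, He, Wang and Xia \cite{CHWX} treat radial potentials in a ball, and describe a multidimensional theory as an open problem. A basic difficulty is that nodal domains need not be small: on some closed three-manifolds, a density one sequence of eigenfunctions has only two of them \cite{JZ}. The set of observation may then contain no nodal domain of these eigenfunctions, and Sturm's comparison argument has nothing to work with.

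We now formulate the problem. Let $(\tilde M,\tilde g,\tilde q)$ be a second problem of the same kind and dimension, with eigenvalues $\mu_n$ and eigenbasis $v_n$. Let $U\ne\emptyset$ be an open subset of $M$, identified by a diffeomorphism with an open subset of $\tilde M$. For compact $K\subset U$, let $d_K(u,v)$ be the infimum of all $\e$ such that every zero in $K$ of either function lies within $g$-distance $\e$ of a zero in $U$ of the other. Since the nodal sets are $O(\la^{-1/2})$-dense, \emph{any} two problems satisfy
\begin{equation}\label{trivial}
d_K(u_n,v_n)=O(n^{-1/d}).
\end{equation}
Our main result, Theorem \ref{main}, says that a logarithmic improvement of this bound forces the metrics to agree. If
\begin{equation}\label{hyp}
d_K(u_n,v_n)=o\big(n^{-1/d}/\log n\big)\quad\text{for every compact }K\subset U
\end{equation}
along a set of indices of upper density one, then
\begin{equation}\label{concl}
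(\vol\tilde M)^{-2/d}\,\tilde g=(\vol M)^{-2/d}\,g\quad\text{on }U.
\end{equation}
No genericity, analyticity or dynamical assumption is made. As far as we know, this is new even when $U=M=\tilde M$ and all nodal sets coincide exactly. The theorem also treats analytic manifolds, arbitrarily sparse data on negatively curved surfaces, and unordered data.

All of these follow from a substitute for Sturm's comparison theorem in phase space, Theorem \ref{comp}. Write $p=|\xi|_g^2$ and $\tilde p=|\xi|^2_{\tilde g}$. If two sequences of eigenfunctions have nearly the same nodal sets and the ratios $\mu/\la$ tend to $\kappa$, then $\tilde p\ge\kappa p$ wherever the first sequence carries mass. The second sequence may be exponentially small at those points, so we work with complex zeros rather than with $L^2$ estimates.

Three earlier ideas enter the proof. The first is the orthogonality argument of Brelot and Choquet \cite{BC}, by which a nonzero harmonic polynomial has no nonconstant nonnegative factor. Factorization is also the classical tool for recovering band-limited signals from zero crossings \cite{Lo,CO}. The second is the use of plurisubharmonic limits of complexified eigenfunctions, as in Zelditch \cite{Ze}. The third is that a zero set controls the growth of a solution. This is due to Logunov and Malinnikova \cite{LoM} and, for two different equations, to Lin and Lin \cite{LL}; we need a version for zero sets that agree only approximately. Section 2 collects the preliminary results. In Section 3 we first prove the comparison theorem for constant coefficients, then reduce the general case to it by rescaling, and finally solve the inverse problem.

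\section{Preliminary results}

Throughout, $B(x,r)$ is a real ball, $B_r=B(0,r)$, and $D(x,r)\subset\C^d$ is the polydisc with real center $x$ and radius $r$. The symbol $\fint$ denotes an average. An entire function is called \emph{real} if it is real on $\R^d$. The support function of a compact convex set $E\subset\R^d$ is $H_E(y)=\max_{\xi\in E}\xi\cdot y$.

\subsection{Plurisubharmonic functions}
We abbreviate plurisubharmonic to psh, and exclude the constant $-\infty$. The following facts are standard.

\begin{lem}\label{psh}
\textup{(i)} A sequence of psh functions on a domain which is locally bounded above, and does not tend to $-\infty$ locally uniformly, has a subsequence converging in $L^1_\loc$ to a psh function.

\textup{(ii)} If $F_k\to F$ in $L^1_\loc$, all functions being psh, and $z_k\to z$, then $\limsup F_k(z_k)\le F(z)$.

\textup{(iii)} If $F\le0$ is psh on $D(x,2r)$, then $\fint_{D(x,r)\cap\R^d}F\ge C\sup_{D(x,r)}F$, where $C=C(d)>0$.

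\textup{(iv)} If $F_k,G_k$ are psh on $\C^d$ and $F_k+G_k$ is bounded in $L^1_\loc$, then there are pluriharmonic functions $\eta_k$ on $\C^d$ such that $F_k-\eta_k$ is bounded in $L^1(\{|z|<3\})$.
\end{lem}

\begin{proof}
For (i) and (ii) see \cite[Theorem 4.1.9]{Ho}. The Green and Poisson kernels $k$ of the disc $|\zeta|<2$ satisfy $\int_{-1}^1k\le C\inf_{|\zeta|<1}k$, uniformly in the pole. By the Riesz representation this gives (iii) in one variable, and we apply it to each variable in turn.

For (iv), consider the Fr\'echet space of real $F\in L^1_\loc(\C^d)$ such that $dd^cF$ has measure coefficients. The operator $dd^c$ maps it onto the Fr\'echet space of closed real $(1,1)$-currents with measure coefficients, and is therefore open. Since $0\le dd^cF_k\le dd^c(F_k+G_k)$, the currents $dd^cF_k$ form a bounded set. Hence they have potentials that are bounded in $L^1(\{|z|<3\})$.
\end{proof}

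By (iii), psh functions are locally integrable on $\R^d$. Next we describe their tangents at real points.

\begin{lem}\label{tangent}
Let $F$ be psh on a domain in $\C^d$, and put
\[
F_t(x,z)=t^{-1}\big(F(x+tz)-F(x)\big).
\]
Every sequence $t\downarrow0$ has a subsequence along which, for almost every real $x$ in the domain,
\[
F_t(x,z)\to a\cdot\re z+H_E(\im z)\quad\text{in }L^1_\loc(\C^d),
\]
where $a\in\R^d$ and the compact convex set $E$ depend on $x$.
\end{lem}

\begin{proof}
First let $\phi\le0$ be subharmonic in $|\zeta|<4$, let $I=\int_{-1}^1|\phi|$, and let $\omega\in\{1,i\}$. We claim that the quotients $\phi_t(s)=t^{-1}(\phi(s+t\omega)-\phi(s))$ converge in $L^{1/2}(-1,1)$ as $t\downarrow0$, and that $\int_{-1}^1|\phi_t|^{1/2}\le CI^{1/2}$ for $t<1/2$.

In $|\zeta|<2$, the function $\phi$ is the logarithmic potential of a measure of mass $O(I)$, plus a harmonic function whose gradient is $O(I)$ on $|\zeta|<3/2$. So it suffices to treat the potential of a finite signed measure $m$ with compact support. Its quotients satisfy
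\begin{equation}\label{weak}
|\{s\in\R:|\phi_t(s)|>T\}|\le C\|m\|/T\qquad(t,T>0).
\end{equation}
For $\omega=i$ this holds because the vertical derivative of $\log|\zeta-\sigma|$ is a Poisson kernel up to a factor $\pm\pi$, so that $\|\phi_t\|_{L^1}\le\pi\|m\|$. For $\omega=1$, sweep $m$ onto $\R$ by the Poisson kernel, which does not change the potential on $\R$. Then $\phi_t/\pi$ is the Hilbert transform of a function of $L^1$ norm at most $\|m\|$, and \eqref{weak} is Kolmogorov's inequality.

The quotients converge almost everywhere if $m$ is a smooth density on $\R$, or if $\supp m\cap\R$ is a null set. Sums of such measures are dense in total variation. By \eqref{weak} the quotients converge in measure on $(-1,1)$ for every $m$, and $|\phi_t|^{1/2}$ is uniformly integrable there with the stated bound. This proves the claim.

The lemma is local, so we may assume $F\le0$. Apply the claim on the complex lines through real points in a fixed real direction. Since $F\in L^1_\loc(\R^d)$, Fubini's theorem and dominated convergence show that $F_t(\cdot,z)$ converges in $L^{1/2}_\loc(dx)$ when $z$ is real or purely imaginary, with bounds locally uniform in $z$. For real $\xi$ and $s>0$,
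\[
F_t(x,\xi+z)=F_t(x,\xi)+F_t(x+t\xi,z),\qquad F_t(x,sz)=sF_{st}(x,z).
\]
Translations are continuous in $L^{1/2}$, so the convergence and the bounds extend to all $z$. Moreover, the limit $G$ satisfies, almost everywhere,
\begin{equation}\label{ident}
G(x,\xi+z)=a(x)\cdot\xi+G(x,z),\qquad G(x,sz)=sG(x,z).
\end{equation}

By dominated convergence, $F_t\to G$ in $L^{1/2}_\loc(dx\,dz)$. Along a subsequence, $F_t(x,\cdot)\to G(x,\cdot)$ in $L^{1/2}_\loc(\C^d)$ for almost every $x$. The local maximum principle with exponent $1/2$ (\cite[Theorem 9.20]{GT}, after mollification) shows that these psh functions are locally bounded above. They vanish at $z=0$, so by Lemma \ref{psh}(i) they converge in $L^1_\loc$ to a psh function. For almost every $x$ this function satisfies \eqref{ident} for all rational $\xi,s$, and hence for all $\xi,s$. Thus $G(x,z)-a(x)\cdot\re z$ is psh and depends only on $\im z$. It is therefore convex, and being positively homogeneous it is a support function.
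\end{proof}

\subsection{Known results on solutions and nodal sets}
The zero set of a nonzero real analytic function is an analytic hypersurface outside a closed set of dimension at most $d-2$. A closed set of that dimension does not disconnect a ball or $\R^d$.

Consider real solutions of an elliptic equation $\Div(A\nabla v)+cv=0$ with smooth real coefficients. Positive solutions satisfy Harnack's inequality, and a nonzero solution changes sign near each of its zeros. For $0<\sigma\le1$ and small $t$ we have the three balls inequality
\begin{equation}\label{three}
\|v\|_{B(x,2t)}\le C\,\|v\|_{B(x,\sigma t)}^{\vartheta}\,\|v\|_{B(x,4t)}^{1-\vartheta},
\end{equation}
in $L^2$ norms and in maximum norms. Here $C$ and $\vartheta\in(0,1)$ depend only on $\sigma$, the dimension, the ellipticity and $C^1$ bounds for the coefficients; see \cite{ARRV}.

The following crude form of the Donnelly--Fefferman estimate \cite{DF} is enough for us.

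\begin{lem}\label{crude}
For each compact $K\subset M$ there is $C$ such that, for large $n$,
\[
\Big|\log\sup_{B(x,1/\la_n)}|u_n|\Big|\le\la_n^C,\qquad x\in K.
\]
\end{lem}

\begin{proof}
Write $\la=\la_n$. Interior estimates give the upper bound for $|u_n|$. Since $\|u_n\|_{H^1}^2\le C\la$, the Sobolev and H\"older inequalities show that a boundary collar of width $\la^{-C_1}$ carries at most half of the mass of $u_n$. So there is a ball outside the collar whose radius and mass are at least $\la^{-C_2}$. As the boundary is Lipschitz, this ball is joined to $B(x,1/\la)$ by a Harnack chain of $J=O(\log\la)$ balls.

The function $u_n(x)e^{s\sqrt\la}$ solves the fixed equation $(\Delta_g+\partial_s^2-q)V=0$, and its $L^2$ norm on $M\times(-1,1)$ is at most $2e^{\sqrt\la}$. Iterating \eqref{three} along the chain gives $\log\sup_{B(x,1/\la)}|u_n|\ge-C\vartheta^{-J}\sqrt\la$, as required.
\end{proof}

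\subsection{Semiclassical measures}
Let $n_k\to\infty$ and $h_k=\la_{n_k}^{-1/2}$. A \emph{semiclassical measure} of $(u_{n_k})$ is a measure $\nu$ such that, along a subsequence,
\[
\langle\Op_{h_k}(a)u_{n_k},u_{n_k}\rangle\to\int a\,d\nu,\qquad a\in C_c^\infty(T^*M).
\]
Such measures exist, are nonnegative, and are supported in $S^*M=\{p=1\}$. If $M$ is closed, they are probability measures invariant under the geodesic flow \cite[Chapter 5]{Zw}. In that case we also have the local Weyl law \cite[Chapter 15]{Zw}: for a classical pseudodifferential operator $B$ of order zero with principal symbol $b$,
\begin{equation}\label{lweyl}
\frac1N\sum_{n\le N}\langle Bu_n,u_n\rangle\to\fint_{S^*M}b,
\end{equation}
where the average is taken in Liouville measure.

\begin{lem}[{\cite[Theorem 3]{DJN}}]\label{djn}
If $M$ is a closed surface of negative curvature and $q=0$, then every semiclassical measure has support $S^*M$.
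\end{lem}

In general we use the following weaker statement.

\begin{lem}\label{dense}
Let $S\subset\N$ have upper density one, and let $O\subset T^*M$ be nonempty, open and conic. Then $\nu(O)>0$ for some semiclassical measure $\nu$ of $(u_n)_{n\in S}$.
\end{lem}

\begin{proof}
Take a real $0\ne a\in C_c^\infty(O)$ with $|p-1|\le1/4$ on $\supp a$. Let $B=\Op_h(a)$, with kernel compactly supported in $M\times M$. Computing Hilbert--Schmidt norms, we find
\begin{align*}
(2\pi h)^d\sum_n\|Bu_n\|^2&\to\int a^2,\\
(2\pi h)^d\sum_n(h^2\la_n-1)^2\|Bu_n\|^2&\to\int(p-1)^2a^2.
\end{align*}
So the indices with $|h^2\la_n-1|\le1/2$ contribute at least $ch^{-d}$ to $\sum\|Bu_n\|^2$. Let $N\to\infty$ so that $\#(S\cap[1,N])/N\to1$, and take $h^2=2/\la_N$. These indices are then at most $N\le Ch^{-d}$, and those outside $S$ contribute $o(N)$. Hence $\|Bu_n\|\ge c'$ for some $n\in S$ with $|h^2\la_n-1|\le1/2$. Along a subsequence $h^2\la_n\to s^2$ with $s>0$, and we obtain a measure with $\int a(x,s\xi)^2\,d\nu>0$.
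\end{proof}

\section{Main results}

\subsection{A related problem for entire functions}
We begin with two Helmholtz equations on $\R^d$. No growth condition will be imposed on the second solution, so we first derive one from its sign.

\begin{lem}\label{growth}
Let $f\not\equiv0$ be a real entire function of exponential type on $\C^l$, and let $V$ be real and harmonic on $\R^l$. If $fV\ge0$ on $\R^l$, then $V$ extends to an entire function of exponential type.
\end{lem}

\begin{proof}
By the Poisson formula, $V$ is entire and
\begin{equation}\label{ext}
\sup_{D(x,4c_0r)}|V|\le C\sup_{B(x,r)}|V|
\end{equation}
for a small $c_0=c_0(l)$. Assume $V\not\equiv0$ and $\max_{|z|\le1}|f|=1$. Put $m(r)=\sup_{B_r}|V|$ and let $r\ge1$.

Expand $f=\sum f_j$ and $V=\sum V_k$ in homogeneous polynomials. On $B_r$ we have $|f_j|\le16^{-j}e^{Cr}$ by Cauchy's estimate, and $(\fint_{B_r}V_k^2)^{1/2}\le4^km(r/4)$. The harmonic polynomial $V_k$ is orthogonal to $f_j$ for $j<k$. Therefore
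\begin{equation}\label{upper}
\fint_{B_r}|fV|=\fint_{B_r}fV\le\sum_{j\ge k}16^{-j}4^ke^{Cr}m(r/4)\le2e^{Cr}m(r/4).
\end{equation}

For a lower bound, let $T>0$, and let $x_0$ maximize $(1-|x|/r)^{Tr}|V(x)|$ on $B_r$. Put $\delta=1-|x_0|/r$ and $\rho=c_0\delta r$. By \eqref{ext}, $|V|\le C2^{Tr}|V(x_0)|$ on $D(x_0,2\rho)$. Also $|f|\le e^{Cr}$ there. Hadamard's three circles theorem, with center $x_0$ and radii $\rho,2r,4r$, gives
\[
\sup_{D(x_0,\rho)}\log|f|\ge-Cr\log(2/\delta).
\]
Apply Lemma \ref{psh}(iii) to $\log|f|$ and $\log|V|$, after subtracting their upper bounds. Jensen's inequality on the cube $D(x_0,\rho)\cap\R^l\subset B_r$ then yields
\[
\fint_{B_r}|fV|\ge\delta^{C_1r}e^{-C(1+T)r}|V(x_0)|,
\]
where $C_1$ does not depend on $T$. Take $T=C_1$. Since $\delta^{Tr}|V(x_0)|\ge2^{-Tr}m(r/2)$, comparison with \eqref{upper} gives $m(r/2)\le e^{Cr}m(r/4)$. Hence $\log m(r)=O(r)$, and \eqref{ext} finishes the proof.
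\end{proof}

The next lemma is an asymptotic form of the Brelot--Choquet argument. We write $z=x+iy$, and $A$ is a constant positive definite matrix.

\begin{lem}\label{factor}
For a sequence $h\downarrow0$, let $w_h,\beta_h$ be real entire functions such that $\beta_h\ge0$ on $\R^d$ and $v_h=w_h\beta_h$ solves $h^2\Div(A\nabla v_h)+v_h=0$. Suppose that, in $L^1_\loc(\C^d)$,
\[
h\log|w_h|\to b\cdot x+H_W(y),\qquad h\log|\beta_h|\to a\cdot x+H_E(y),
\]
where $W,E$ are compact, convex and symmetric about $0$. Then $E=\{0\}$, and $A\xi\cdot\xi\ge1$ at every extreme point $\xi$ of $W$.
\end{lem}

\begin{proof}
By a linear change of variables we may take $A=I$. Moving the factor $e^{b\cdot z/h}$ from $w_h$ to $\beta_h$, we may also take $b=0$. Put $L=W+E$ and $\rho^2=1+|a|^2$. We first show that
\begin{equation}\label{eik}
a\cdot\xi=0,\quad|\xi|=\rho\qquad\text{at every extreme point $\xi$ of }L.
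\end{equation}
Exposed points are dense among extreme points, so let $\xi$ be exposed. Then $H_L$ is differentiable at some $y_0$ with gradient $\xi$. The functions $F_h=e^{-(a-i\xi)\cdot z/h}v_h$ satisfy
\[
h\log|F_h|\to H_L(y)-\xi\cdot y,
\]
and the limit is $o(|z-iy_0|)$ near $iy_0$. Given $\e\in(0,1)$, maximize $|F_h(z)|e^{-\e|z-iy_0|/h}$ on a sufficiently small closed ball about $iy_0$. By Lemma \ref{psh}(ii), the maximum points $z_h$ tend to $iy_0$. Hence $G(\zeta)=F_h(z_h+h\zeta)/F_h(z_h)$ is bounded by $e$ on $|\zeta|\le1/\e$ for small $h$, and its first and second derivatives at $0$ are $O(\e)$. The equation for $G$ at $0$ now reads $(a-i\xi)\cdot(a-i\xi)+1=O(\e)$. This proves \eqref{eik}.

It remains to show that $E=\{0\}$. Suppose $0\ne\eta\in E$. For $\xi\in W$ both points $\xi\pm\eta$ lie in $L$. By \eqref{eik}, $W\subset a^\perp\cap B_\tau$ for some $0<\tau<\rho$. The function $V_h=e^{-a\cdot z/h}v_h$ satisfies
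\[
\rho^2V_h=(-h^2\Delta-2h\partial_a)V_h,\qquad |V_h|\le e^{o(1/h)}\ \text{ on }B_2,
\]
where $\partial_a=a\cdot\nabla$. Fix a small $\e>0$ and put $m=\lfloor\e/h\rfloor$. Choose $0\le\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$ and $|\partial^\gamma\chi|\le(Cm)^{|\gamma|}$ for $|\gamma|\le2m$; see \cite[Theorem 1.4.2]{Ho}. Integration by parts gives
\begin{equation}\label{parts}
\int\chi w_hV_h\,dx=\rho^{-2m}\int V_h\,(-h^2\Delta+2h\partial_a)^m(\chi w_h)\,dx.
\end{equation}

Let $x\in B_2$ and let $\omega$ be a real unit vector. By Lemma \ref{psh}(ii), uniformly for bounded $\zeta_1,\zeta_2\in\C$,
\[
|w_h(x+\zeta_1\omega+\zeta_2a)|\le e^{(\tau|\zeta_1|+o(1))/h}.
\]
For $j+l\le2m$, Cauchy's estimate with radii $jh/\tau$ and $1$, together with Stirling's formula, gives $|(h\partial_\omega)^j(h\partial_a)^lw_h|\le\tau^j(2\e)^le^{o(1/h)}$. By Leibniz's rule,
\[
|(h\partial_\omega)^j(h\partial_a)^l(\chi w_h)|\le(\tau+C\e)^j(C\e)^le^{o(1/h)}.
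\]
Moreover, $\Delta^j=c_j\fint_{|\omega|=1}\partial_\omega^{2j}\,d\omega$ with $0<c_j\le C(1+j)^d$. Expanding the power in \eqref{parts}, we obtain for small $\e$
\[
\int\chi w_hV_h\,dx\le\Big(\frac{(\tau+C\e)^2+C\e}{\rho^2}\Big)^me^{o(1/h)}\le e^{-c/h},\qquad c>0.
\]
Since $w_hV_h=e^{-a\cdot x/h}w_h^2\beta_h\ge0$ on $\R^d$, it follows that $\int_{B_1}|w_hV_h|\le e^{-c/h}$.

On the other hand, $h\log|w_hV_h|\to H_W(y)+H_L(y)$, and this limit lies between $0$ and $C|y|$. Lemma \ref{psh}(iii) on $D(0,2r)$ and Jensen's inequality give
\[
\liminf_{h\to0}h\log\int_{B_1}|w_hV_h|\ge-Cr
\]
for every small $r>0$. This is a contradiction.
\end{proof}

\begin{thm}\label{helm}
Let $A_0,A$ be positive definite matrices, and let $u,v$ be nonzero real solutions of
\[
\Div(A_0\nabla u)+u=0,\qquad\Div(A\nabla v)+v=0\quad\text{on }\R^d.
\]
If $u$ is a tempered distribution and $Z(u)=Z(v)$, then $A\theta\cdot\theta\ge1$ for all $\theta\in\supp\hat u$.
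\end{thm}

\begin{proof}
We may take $A_0=I$. Then $\supp\hat u$ lies on the unit sphere, so $u$ is entire and
\begin{equation}\label{pw}
|u(z)|\le C(1+|z|)^Ce^{|\im z|}.
\end{equation}

\emph{Step 1: a common factor.} By uniqueness in the Cauchy problem, the analytic sets $\{u=0,\nabla u=0\}$ and $\{v=0,\nabla v=0\}$ contain no hypersurface. The complement of their union is therefore connected, and there $v/u$ extends to a continuous function without zeros. So we may assume $uv\ge0$. Lemma \ref{growth}, applied on $\R^{d+1}$ to $u(A^{1/2}x)$ and $v(A^{1/2}x)e^{x_{d+1}}$, shows that $v$ is entire of exponential type.

Since the second Cousin problem is solvable on $\C^d$, there is an entire function $w$ whose divisor is the minimum of the divisors of $u$ and $v$. This divisor is invariant under conjugation, so $\overline{w(\bar z)}=e^{\gamma(z)}w(z)$ with $\gamma$ entire and purely imaginary on $\R^d$. Replacing $w$ by $e^{\gamma/2}w$, we make $w$ real. Write
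\[
u=w\alpha,\qquad v=w\beta.
\]
Then $\alpha\beta\ge0$ on $\R^d$. The common zeros of $\alpha$ and $\beta$ have complex codimension at least two, so the real ones do not disconnect $\R^d$. At all other real points $\alpha+\beta\ne0$. After changing the sign of $w$ if necessary, we thus have $\alpha,\beta\ge0$ on $\R^d$.

\emph{Step 2: passage to large scales.} Put $u_h=u(\cdot/h)$ and $v_h=v(\cdot/h)$. The functions $h\log|u_h|$ and $h\log|v_h|$ are locally bounded above. Their values at $hx_1$ tend to $0$ if $x_1\in\R^d\setminus Z(u)$. So both converge in $L^1_\loc(\C^d)$ along a sequence $h\downarrow0$.

Apply Lemma \ref{psh}(iv) to $h\log|w(\cdot/h)|$ and $h\log|\alpha(\cdot/h)|$. After averaging under conjugation, the pluriharmonic corrections have the form $\re\gamma_h$ with $\gamma_h$ real entire. Set
\[
w_h=e^{-\gamma_h/h}w(\cdot/h),\qquad\alpha_h=u_h/w_h,\qquad\beta_h=v_h/w_h.
\]
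These are real entire functions, and $\alpha_h,\beta_h\ge0$ on $\R^d$. Along a subsequence,
\[
h\log|w_h|\to\Theta,\qquad h\log|\alpha_h|\to P,\qquad h\log|\beta_h|\to P'
\]
in $L^1_\loc(\{|z|<3\})$. The limits are psh and invariant under conjugation, and $h\log|u_h|\to\Phi:=\Theta+P$.

Fix $\theta\in\supp\hat u$. We claim that
\begin{equation}\label{ray}
\Phi(z)\le|\im z|,\qquad\Phi(\zeta x)\ge(\theta\cdot x)|\im\zeta|
\end{equation}
whenever $x$ is real, $\theta\cdot x>0$, $\zeta\in\C$ and $|z|,|\zeta x|<3$. The first inequality follows from \eqref{pw}. For the second, let $0<\tau<\theta\cdot x$. For some real $x_0$, the function $\zeta\mapsto u(x_0+\zeta x)$ has exponential type $\sigma>\tau$. Otherwise all these functions would have spectrum in $[-\tau,\tau]$ by the Paley--Wiener--Schwartz theorem, and then $\supp\hat u\subset\{|\xi\cdot x|\le\tau\}$. This function is real and polynomially bounded on $\R$. By the Ahlfors--Heins theorem \cite[Chapter 7]{Bo},
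\[
h\log|u_h(hx_0+\zeta x)|\to\sigma|\im\zeta|\quad\text{for almost every }\zeta.
\]
Lemma \ref{psh}(ii) and upper semicontinuity give $\Phi(\zeta x)\ge\tau|\im\zeta|$ for all admissible $\zeta$, and \eqref{ray} follows.

\emph{Step 3: tangents.} Choose a real point $x_*$ near $\theta$ at which Lemma \ref{tangent} applies to $\Theta,P,P'$ along one sequence $t\downarrow0$. Denote the three convex sets by $W,E,E'$. They are symmetric, by invariance under conjugation.

Substitute $x_*+tz$ for $z$ in $w_h,\alpha_h,\beta_h$, and divide these functions by $e^{\Theta(x_*)/h}$, $e^{P(x_*)/h}$, $e^{P'(x_*)/h}$, respectively. If $h=h(t)$ tends to zero fast enough, then both factorizations $u_h=w_h\alpha_h$ and $v_h=w_h\beta_h$ satisfy the hypotheses of Lemma \ref{factor}, with small parameter $h/t$. The first gives $E=\{0\}$. The second gives $A\xi\cdot\xi\ge1$ at all extreme points of $W$.

By \eqref{ray}, $\Phi(x_*)=0$. Since $E=\{0\}$, we have
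\[
t^{-1}\Phi(x_*+tz)\to b\cdot\re z+H_W(\im z)
\]
for some $b\in\R^d$. Again by \eqref{ray}, the left side is at most $|\im z|$, and it is at least $\theta\cdot x_*$ at $z=ix_*$. Hence $W\subset\overline{B_1}$, and $H_W(x_*)\ge\theta\cdot x_*$ by Lemma \ref{psh}(ii). So some extreme point $\xi$ of $W$ satisfies
\[
|\xi|\le1,\qquad\xi\cdot x_*\ge\theta\cdot x_*,\qquad A\xi\cdot\xi\ge1.
\]
Now let $x_*\to\theta$. Since $|\theta|=1$, the first two inequalities force $\xi\to\theta$, and the third proves the theorem.
\end{proof}

The inequality can be strict. For example, take $u=\sin x_1$ and $v=e^{ax_2}\sin x_1$, with $0<a<1$, $A_0=I$ and $A=(1-a^2)^{-1}I$.

\subsection{Reduction to the scale of one wavelength}
We call a sequence $(V_k)$ \emph{admissible} if the $V_k$ are nonzero real solutions of $\Div(A_k\nabla V_k)+c_kV_k=0$ on balls exhausting $\R^d$, where the coefficients converge in $C^\infty_\loc$ to constants and $\lim A_k$ is positive definite. We first show that rapid but regular growth is incompatible with a thin limiting zero set.

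\begin{lem}\label{steep}
Let $f\not\equiv0$ be real analytic on $\R^d$. There is no admissible sequence $(V_k)$ whose zeros accumulate in $B_3$ only on $Z(f)$ and which satisfies
\[
\sup_{B_1}|V_k|=1,\qquad\sup_{B_2}|V_k|=e^{T_k},\qquad\sup_{B_3}|V_k|\le e^{12T_k},\qquad T_k\to\infty.
\]
\end{lem}

\begin{proof}
Suppose there is one. By Harnack's inequality, a subsequence of $T_k^{-1}\log|V_k|$ converges locally uniformly on each component $G$ of $B_3\setminus Z(f)$ to a constant $c_G\in[-\infty,12]$. Along this subsequence put
\[
\ell(y)=\limsup_{k\to\infty,\ y'\to y}T_k^{-1}\log|V_k(y')|,\qquad y\in B_3.
\]
This function is upper semicontinuous and at most $12$.

Suppose that $G$ contains a cone with vertex $y$, that is, the closed balls $\overline{B(y+t\omega,\sigma t)}$ for a unit vector $\omega$, some $\sigma\in(0,1)$ and all small $t>0$. Then $\ell(y)\ge c_G$, while \eqref{three} gives
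\[
\ell(y)\le\vartheta c_G+(1-\vartheta)\sup_{B(y,6t)}\ell.
\]
Letting $t\to0$, we conclude that $\ell(y)=c_G$.

Every point is the vertex of such a cone, as the lowest order Taylor term of $f$ shows. At a point where $Z(f)$ is a smooth hypersurface there are cones on both sides, so $\ell$ is constant near that point. The remaining points of $Z(f)$ do not disconnect $B_3$. Hence all $c_G$ are equal, and $\ell$ is constant on $B_3$. But $\ell(0)\le0$, and $\ell\ge1$ somewhere on $\overline{B_2}$.
\end{proof}

For exactly equal zero sets, the next lemma is essentially \cite[Theorem 1.2]{LL}. The iteration in its proof is the one used for Carleson estimates. It is the only source of the logarithm in \eqref{hyp}.

\begin{lem}\label{compact}
Let $(V_k)$ be admissible, and let $f_k\to f$ in $C^\infty_\loc(\R^d)$, where $f\not\equiv0$ is real analytic. Let $N_k\to\infty$ and $s_k=1/\log N_k$. Assume that, uniformly for $x$ in any bounded set and for large $k$,
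\begin{itemize}
\item[(a)] $\big|\log\sup_{B(x,s_k)}|V_k|\big|\le N_k$;
\item[(b)] if $V_k(x)=0$, then $x$ lies within $o(s_k)$ of a zero of $f_k$.
\end{itemize}
Then $V_k/\sup_{B_1}|V_k|$ is locally uniformly bounded.
\end{lem}

\begin{proof}
Put $m(x,s)=\log\sup_{B(x,s)}|V_k|$ and $T(x,s)=m(x,2s)-m(x,s)$. If the lemma fails, then $T(0,R)\to\infty$ along a subsequence, for some $R\ge1$. Call $(x,s)$ \emph{stable} if
\[
m(x,3s)-m(x,s)\le12\,T(x,s).
\]

Suppose that $s\ge s_k$ and that $(x,s)$ is not stable. Put $s'=\max\{s/2,s_k\}$. Let $y_0=x,y_1,\dots,y_6$ be equally spaced on the segment from $x$ to a maximum point of $|V_k|$ in $\overline{B(x,3s)}$. Then $B(y_{j+1},s')\subset B(y_j,2s')$, so
\[
m(x,3s)\le m(y_6,s')\le m(x,s)+\sum_{j=0}^5T(y_j,s').
\]
Thus $T(x',s')>2T(x,s)$ for some $x'$ with $|x'-x|\le3s$.

Start from $(0,R)$, and pass from $(x,s)$ to $(x',s')$ as long as the pair is not stable. After $j\le2\log N_k$ steps we have $T\ge2^j$ and $|x|\le6R+3js_k\le6R+6$. By (a), $T\le2N_k$ in this region. Since $2\log2>1$, the process stops within $2\log N_k$ steps for large $k$. We obtain stable pairs $(x_k,r_k)$ with $x_k$ bounded, $s_k\le r_k\le R$ and $T(x_k,r_k)\to\infty$.

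Pass to a subsequence along which $x_k$ and $r_k$ converge. After multiplication by suitable constants, a subsequence of $f_k(x_k+r_k\,\cdot)$ converges locally uniformly to a real analytic $f_*\not\equiv0$. This is clear if $\lim r_k>0$. If $r_k\to0$, choose $l$ such that $f$ has a nonzero derivative of order $l$ at $\lim x_k$. The Taylor polynomial of degree $l$ of $f_k(x_k+r_k\,\cdot)$ then has norm at least $cr_k^l$, and the remainder is $O(r_k^{l+1})$. So in this case $f_*$ is a nonzero polynomial.

By (b) and $r_k\ge s_k$, the zeros of the admissible sequence $e^{-m(x_k,r_k)}V_k(x_k+r_k\,\cdot)$ accumulate only on $Z(f_*)$. This contradicts Lemma \ref{steep}.
\end{proof}

We return to the two eigenvalue problems of the Introduction. Sequences $(u_{n_k})$ and $(v_{m_k})$ with $n_k,m_k\to\infty$ are called \emph{nodally close on $U$} if, for every compact $K\subset U$,
\begin{equation}\label{close}
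d_K(u_{n_k},v_{m_k})=o\big(\Lambda_k^{-1/2}/\log\Lambda_k\big),\qquad\Lambda_k=\max\{\la_{n_k},\mu_{m_k}\}.
\end{equation}
This notion is symmetric in the two problems. It holds in particular when the nodal sets coincide in $U$.

\begin{thm}\label{comp}
Let $(u_{n_k})$ and $(v_{m_k})$ be nodally close on $U$, and let $\mu_{m_k}/\la_{n_k}\to\kappa\in[0,\infty]$. Then every semiclassical measure $\nu$ of $(u_{n_k})$ satisfies
\[
\tilde p\ge\kappa p\quad\text{on }\supp\nu\cap T^*U.
\]
In particular, $\kappa<\infty$ if this set is nonempty.
\end{thm}

\begin{proof}
Recall that $p=1$ on $\supp\nu$. Suppose that $\tilde p(x_0,\xi_0)<\kappa$ at a point of $\supp\nu\cap T^*U$, so that $\kappa>0$. We work in a coordinate chart in $U$ about $x_0$, and pass to subsequences freely. Choose real $\chi,\psi\in C_c^\infty(\R^d)$ with $\chi(x_0)\psi(\xi_0)\ne0$, with $\chi$ supported in the chart, and with
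\begin{equation}\label{less}
\tilde p<\kappa\quad\text{on }\supp\chi\times\supp\psi.
\end{equation}
Let $\varphi_k$ be the product of $u_{n_k}$ with a fixed cutoff in the chart that equals $1$ near $\supp\chi$. Put $h_k=\la_{n_k}^{-1/2}$ and
\[
I_k(x)=\int|\varphi_k(x+h_ky)|^2(1+|y|)^{-d-1}\,dy.
\]
Then $I_k>0$ and $\int I_k\,dx\le C$. Since $(x_0,\xi_0)\in\supp\nu$, we also have $\|\chi\,\psi(-ih_k\nabla)\varphi_k\|_{L^2}\ge c$. Hence there are points $x_k\to x_*$ in $\supp\chi$ with
\[
|\psi(-ih_k\nabla)\varphi_k(x_k)|^2\ge c'I_k(x_k).
\]

Define
\[
f_k(y)=I_k(x_k)^{-1/2}\varphi_k(x_k+h_ky),\qquad V_k(y)=v_{m_k}(x_k+h_ky).
\]
Both sequences are defined on balls exhausting $\R^d$. The $f_k$ have norm one in $L^2((1+|y|)^{-d-1}dy)$. They converge weakly in this space, and in $C^\infty_\loc$ by elliptic estimates, to a tempered function $u$ with
\[
\Div\big(g^{-1}(x_*)\nabla u\big)+u=0,\qquad\psi(-i\nabla)u(0)\ne0.
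\]
In particular, $\supp\hat u$ meets $\supp\psi$.

By \eqref{close}, on bounded sets every zero of $f_k$ or $V_k$ lies within $o(1/\log\Lambda_k)$ of a zero of the other. Since $u\not\equiv0$, the function $V_k$ has no zeros in some fixed ball. Thus $v_{m_k}$ has no zeros in a ball of radius $ch_k$, which implies $\mu_{m_k}\le Ch_k^{-2}$. So $\kappa<\infty$, and $(V_k)$ is admissible.

Lemma \ref{crude} now gives hypothesis (a) of Lemma \ref{compact} with $N_k=\Lambda_k^C$, and we have just checked (b). Hence $V_k/\sup_{B_1}|V_k|$ converges in $C^\infty_\loc$ to a nonzero solution of
\[
\Div\big(\tilde g^{-1}(x_*)\nabla v\big)+\kappa v=0.
\]
Both $u$ and $v$ change sign near each of their zeros. These zeros are therefore limits of zeros of $f_k$ and $V_k$, respectively, and it follows that $Z(u)=Z(v)$. Theorem \ref{helm} gives $\tilde p(x_*,\cdot)\ge\kappa$ on $\supp\hat u$, contrary to \eqref{less}.
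\end{proof}

\subsection{Solutions of the inverse nodal problem}
When the nodal sets are given without their order, Weyl's law no longer determines $\kappa$. We replace it by an averaging argument.

\begin{lem}\label{unordered}
Let $U=M=\tilde M$ be closed, and let $\pi$ be a permutation of $\N$ such that $(u_n)$ and $(v_{\pi(n)})$ are nodally close on $M$. Then the Poisson bracket $\{p,\tilde p\}$ vanishes identically.
\end{lem}

\begin{proof}
Put $\kappa_n=\mu_{\pi(n)}/\la_n$ for large $n$. Semiclassical measures on $M$ are nonzero, so Theorem \ref{comp}, used in both directions, shows that $\kappa_n$ and $1/\kappa_n$ are bounded. By \eqref{weyl}, $C^{-1}n\le\pi(n)\le Cn$. Hence
\begin{equation}\label{harm}
\sum_{n\le N}\frac1{\pi(n)}=\log N+O(1).
\end{equation}
Let $B$ be a self-adjoint pseudodifferential operator with principal symbol $b=(p/\tilde p)^{d/2}$. The Liouville average $\bar b$ of $b$ on $\{p=1\}$ is the ratio of the volumes of $\{\tilde p\le1\}$ and $\{p\le1\}$, that is, $\bar b=\vol\tilde M/\vol M$. Set
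\[
e_n=\bar b\,\frac{n}{\pi(n)}-\langle Bu_n,u_n\rangle.
\]
By \eqref{lweyl} and \eqref{harm}, $\sum_{n\le N}e_n/n=o(\log N)$.

By \eqref{weyl}, the first term of $e_n$ is $\kappa_n^{-d/2}+o(1)$. So along a subsequence which converges to a semiclassical measure $\nu$ and on which $\kappa_n\to\kappa$,
\begin{equation}\label{defect}
e_n\to\int(\kappa^{-d/2}-b)\,d\nu.
\end{equation}
The integrand is nonnegative on $\supp\nu$ by Theorem \ref{comp}. Thus $\liminf e_n\ge0$, and consequently $\sum_{n\le N}|e_n|/n=o(\log N)$. Partial summation gives $\liminf N^{-1}\sum_{n\le N}|e_n|=0$. Hence $e_n\to0$ along a set $S$ of upper density one.

By \eqref{defect}, $b$ is constant on the support of each semiclassical measure of $(u_n)_{n\in S}$. These supports are invariant under the geodesic flow, so $\{p,b\}=0$ on them. Their union is dense in $S^*M$ by Lemma \ref{dense}, and the result follows.
\end{proof}

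We can now state and prove the main theorem.

\begin{thm}\label{main}
Let $(M,g,q)$, $(\tilde M,\tilde g,\tilde q)$ and $U$ be as in the Introduction, with arbitrary real orthonormal eigenbases $(u_n)$ and $(v_n)$.
\begin{itemize}
\item[(i)] Suppose that $d_K(u_n,v_n)=o(n^{-1/d}/\log n)$ for every compact $K\subset U$, as $n\to\infty$ in a set $S$ of upper density one. Then
\[
(\vol\tilde M)^{-2/d}\,\tilde g=(\vol M)^{-2/d}\,g\quad\text{on }U.
\]
\item[(ii)] If in addition both Riemannian manifolds are closed, simply connected and real analytic, then they are isometric after scaling to unit volume.
\item[(iii)] Suppose that $M$ and $\tilde M$ are closed surfaces of negative curvature and $q=\tilde q=0$. If some two sequences $(u_{n_k})$ and $(v_{m_k})$ are nodally close on $U$, then $\tilde g$ is a constant multiple of $g$ on $U$.
\item[(iv)] Suppose that $U=M=\tilde M$ is closed and that the two eigenbases have the same nodal sets up to a permutation, or are merely nodally close after a permutation. Then $\tilde p$ is a first integral of the geodesic flow of $g$. In particular, $\tilde g$ is a constant multiple of $g$ if this flow has a dense orbit in $S^*M$, or if $M$ is an orientable surface of genus at least two.
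\item[(v)] Conversely, let $M=\tilde M$ be a closed surface, let $q=0$, and let $\tilde p$ be a first integral of the geodesic flow of $g$. Then $\tilde q$ and the eigenbases can be chosen so that the nodal sets agree up to a permutation.
\end{itemize}
\end{thm}

\begin{proof}
(i) By \eqref{weyl}, $\mu_n/\la_n\to\kappa=(\vol M/\vol\tilde M)^{2/d}$, and the two sequences indexed by $S$ are nodally close on $U$. By Theorem \ref{comp}, the open conic set $\{\tilde p<\kappa p\}\subset T^*U$ is null for every semiclassical measure of $(u_n)_{n\in S}$. By Lemma \ref{dense} it is empty. Exchanging the two problems gives $p\ge\kappa^{-1}\tilde p$. Thus $\tilde p=\kappa p$ on $T^*U$, which is \eqref{concl}.

(ii) An isometry between connected open subsets of complete, simply connected analytic Riemannian manifolds extends to a global isometry \cite[Chapter VI, Corollary 6.4]{KN}.

(iii) Pass to a subsequence with $\mu_{m_k}/\la_{n_k}\to\kappa\in[0,\infty]$. Lemma \ref{djn} and Theorem \ref{comp}, used in both directions, give $0<\kappa<\infty$ and $\tilde p=\kappa p$ on $T^*U$.

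(iv) The first assertion is Lemma \ref{unordered}. If there is a dense orbit, the continuous invariant function $\tilde p/p$ is constant. On a closed orientable surface of genus at least two, every first integral quadratic in $\xi$ is a constant multiple of $p$, by Kolokol'tsov's theorem \cite{Ko}.

(v) The tensor $\tilde g^{-1}$ is a Killing tensor of $g$. By Carter's commutator formula \cite{Ca}, the operator $L=-\Div_g(\tilde g^{-1}d\,\cdot)$ commutes with $\Delta_g$ whenever this tensor commutes with the Ricci tensor. On a surface this is automatic. So $L$ and $\Delta_g$ have a common real orthonormal eigenbasis $(u_n)$. Write $d\vol_g=\omega^2\,d\vol_{\tilde g}$ with $\omega>0$. Then
\[
\omega L\omega^{-1}=-\Delta_{\tilde g}+\tilde q,\qquad\tilde q=\omega^{-1}\Delta_{\tilde g}\omega,
\]
and the functions $\omega u_n$ form an orthonormal eigenbasis of this operator.
\end{proof}

\begin{rem}
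By \eqref{trivial}, the error in (i) cannot be enlarged to $O(n^{-1/d})$. We do not know whether $o(n^{-1/d})$ suffices. Part (iii) fails for general surfaces: every metric $dx^2+a(x)^2d\varphi^2$ on the torus has, for each $m\in\N$, an eigenfunction with nodal set $\{\sin m\varphi=0\}$. We make no claim about recovering $q$, which already in dimension one is invisible at the accuracy \eqref{hyp}, by the bounds of \cite{CGMZ}.
\end{rem}

\begin{rem}
The theorem covers the general anisotropic problem
\[
-\Div(A(x)\nabla y)+q(x)y=\la\rho(x)y
\]
with the Dirichlet condition on a bounded Lipschitz domain in $\R^d$, for coefficients smooth up to the boundary with $A$ positive definite and $\rho>0$. Multiplying $y$ by a suitable positive function turns this problem into \eqref{sch} with $g=\rho A^{-1}$, and leaves the nodal sets unchanged. Hence the nodal sets in any open subset determine the matrix $A/\rho$ there, up to one constant factor.
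\end{rem}

\end{document}
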